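\documentclass[11pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theo}{\itshape\bfseries Theorem}[section]
\newtheorem{prop}[theo]{\itshape\bfseries Proposition}
\newtheorem{lem}[theo]{\itshape\bfseries Lemma}
\newtheorem{cor}[theo]{\itshape\bfseries Corollary}
\newtheorem{defin}[theo]{\itshape\bfseries Definition}
\newtheorem{remark}[theo]{\itshape\bfseries Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\md}[1]{[\![#1]\!]}
\newcommand{\pf}{\noindent{\sc Proof:} }
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\bems}{\hfill$\lozenge$}

\begin{document}

\title{Generic potentials and uniformly bounded eigenfunctions on tori of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
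\maketitle

\begin{abstract}
On a rational flat torus of dimension at least two, the eigenvalues of the Laplacian have unbounded multiplicities, and its normalized eigenfunctions have unbounded sup norms. W.-M. Wang, answering a question of Toth and Zelditch, showed that in dimension two a generic trigonometric potential removes both phenomena.

We prove this in every dimension $d$. Fix a finite set of frequencies spanning a space of dimension at least $d-1$. For almost every real potential $V$ with these frequencies, the multiplicities of $-\Delta+V$ are bounded, every eigenfunction is concentrated in Fourier space around boundedly many points, and the normalized eigenfunctions are uniformly bounded. The potential need not be small. If the frequencies span a smaller space, boundedness fails for every $V$.
\end{abstract}

\tableofcontents

\section*{\itshape\bfseries Introduction}
\addcontentsline{toc}{section}{\itshape Introduction}

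This paper shows that, on a rational flat torus of any dimension, a generic trigonometric potential makes all eigenfunctions uniformly bounded. Without a potential, the eigenspaces on the square torus are spanned by the lattice points on a sphere. They therefore contain $L^2$-normalized functions whose sup norm is unbounded for $d=2$, and at least of order $E^{(d-2)/4}$ along a sequence of eigenvalues $E$ for $d\geq 3$. The question whether a potential can suppress this growth goes back to Toth and Zelditch (\cite{TZ}). For $d=2$ it was answered by Wang (\cite{Wang}), who obtained bounded multiplicities and exponential localization in Fourier space for trigonometric polynomials satisfying a genericity condition.

For $d\geq3$ we know of no such theorem, apart from cases in which the variables separate. Perturbation theory describes a set of eigenvalues of density one (\cite{FKT1,Fried}). The others are governed by operators in lower dimension, obtained by averaging the potential (\cite{ERT,FKT2}), and this leads to asymptotic expansions for all eigenvalues (\cite{BLM}). These results do not limit the number of eigenvalues that can coincide, or the number of plane waves that an eigenfunction can mix. The difficulty beyond the plane is geometric. A short arc of a large circle contains at most two lattice points, whereas a small cap of a large sphere may contain an entire sphere of lower dimension, with arbitrarily many.

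Our result is the following. Let $S$ be a finite symmetric set of nonzero frequencies whose span has dimension at least $d-1$. Then for almost every real $V=\sum_{l\in S}v_le^{il\cdot x}$ there is a constant $C$ such that every eigenfunction $\varphi$ of $-\Delta+V$ satisfies
\[
\|\varphi\|_{L^\infty}\leq\sum_k|\hat\varphi(k)|\leq C\|\varphi\|_{L^2}.
\]
The condition on $S$ is also necessary (theorem \ref{main}).

The proof is an induction on the dimension. Section 1 formulates the statement to be propagated, whose essential part limits the clustering of eigenvalues modulo a fixed rational number, and collects some elementary tools. In section 2, a gauge transformation replaces the operator near a given frequency by a finite matrix plus an explicit scalar. Section 3 shows that this scalar separates the spectra of different matrices. At the true potential it is too weak to do so directly. We therefore make one Fourier coefficient artificially large, so that the scalar dominates, and return to the true value by analyticity. In section 4 we deduce that an eigenfunction involves only boundedly many of these matrices, and close the induction.

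Several ingredients are borrowed. The averaged operators come from the works cited above, and gauge transformations are a standard device for periodic operators (cf.\ \cite{PS}). The separation of lattice points on spheres, in the manner of Granville and Spencer, and the use of Cartan-type estimates to exclude parameters are familiar from Bourgain's work (\cite{Bour}). We prove the versions we need. Our decay in Fourier space is polynomial of any order rather than exponential, and the exceptional null set is not explicit. Irrational tori and potentials with infinitely many frequencies are not treated.

\subsection*{\itshape\bfseries General Notation}

A lattice $\Gamma$ in a Euclidean space is called {\it rational} if $k\cdot k'\in\mathbb Q$ for all $k,k'\in\Gamma$. A rational torus is a flat torus whose characters are the functions $e^{ik\cdot x}$, with $k$ in a rational lattice $\Gamma\subset\R^d$ of full rank. Its volume is normalized to one. We fix a finite set $S=-S\subset\Gamma\setminus\{0\}$ and a positive integer $\sigma$ with $|l|\leq\sigma$ on $S$. Real potentials with frequencies in $S$ correspond to the vectors $v\in\C^S$ with $v_{-l}=\bar v_l$. ``Almost every'' refers to Lebesgue measure on this real vector space, and $|v|=\sum|v_l|$.

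In Fourier variables, $-\Delta+V$ is the operator
\[
H=|k|^2+\sum_{l\in S}v_lT_l\quad\text{on }\ell^2(\Gamma),\qquad (T_lu)(k)=u(k-l).
\]
Eigenvalues are counted with multiplicity, and $\|\cdot\|$ is the $\ell^2$ norm or the operator norm. The letter $R$ denotes a large parameter. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ do not depend on $R$, nor on the eigenvectors and lattice points considered. We write $O(R^{-\infty})$ for a quantity that is $O(R^{-n})$ for every $n$.

\section{Basic facts on Schr\"odinger operators over a lattice}

Until section \ref{last}, we assume that $S$ spans $\R^d$.

\subsection{Flats and regular operators}

\begin{defin}
\begin{rm}
A {\it flat} is a subspace $W\subset\R^d$ spanned by a subset of $S$, possibly empty. It is {\it proper} if $W\neq\R^d$. If $P_W$ is the orthogonal projection onto $W$, then
\[
\Gamma_W=P_W\Gamma\qquad\text{and}\qquad\Gamma^W=(1-P_W)\Gamma
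\]
are rational lattices in $W$ and $W^\perp$. The {\it averaged operator} of $W$ is
\[
H_W=|q|^2+\sum_{l\in S\cap W}v_lT_l\quad\text{on }\ell^2(\Gamma_W).
\]
\end{rm}
\end{defin}

We fix a rational number $\mu>0$ such that $P_Wk\cdot P_Wk'\in\mu\Z$ for all flats $W$ and all $k,k'\in\Gamma$, and we put
\[
\md{y}=\dist(y,\mu\Z).
\]
The scalar products in $\Gamma^W$ then lie in $\mu\Z$ as well. The data $(\Gamma_W,S\cap W,\mu)$ are of the same kind as $(\Gamma,S,\mu)$, and their flats are the flats contained in $W$.

\begin{defin}\label{regular}
\begin{rm}
The operator $H$ is {\it regular} if it has the following properties.
\begin{itemize}
\item[(R1)] For every $n$ there is a $C$ such that each normalized eigenvector $u$ admits a set $\mathcal C\subset\R^d$ of at most $C$ points with
\begin{equation}\label{loc}
|u(k)|\leq C\,(1+\dist(k,\mathcal C))^{-n}\qquad\forall k\in\Gamma.
\end{equation}
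\item[(R2)] There are $M$ and $\tau$ such that, for all $Q\geq2$ and $x\in\R$, at most $M$ eigenvalues $E\leq Q^2$ satisfy $\md{E-x}\leq Q^{-\tau}$.
\item[(R3)] There is a $c>0$ such that each sufficiently large eigenvalue $E$ satisfies $\md{E-e}\leq E^{-c}$ for some proper flat $W$ and some eigenvalue $e$ of $H_W$.
\end{itemize}
\end{rm}
\end{defin}

For $d=0$ these conditions hold trivially. The third one serves to approximate an arbitrary eigenvalue by one of controlled size.

\begin{lem}\label{descent}
Suppose that $H_W$ satisfies {\rm(R3)} with exponent $c$ for all proper flats $W$. For every $\alpha>0$ there is an integer $C_*=C_*(\alpha,c,d)\geq1$ with the following property. Let $R$ be a large power of two, $W$ a proper flat and $e$ an eigenvalue of $H_W$. Then there are a power of two $Q\in[R,R^{C_*}]$, a flat $W'\subset W$ and an eigenvalue $e'\leq Q^2$ of $H_{W'}$ with
\[
\md{e-e'}\leq\tfrac12Q^{-\alpha}.
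\]
\end{lem}

\pf Starting from $e_0=e$, apply (R3) repeatedly until an eigenvalue not exceeding $R^2$ is reached. The flat decreases at every step, so the resulting sequence $e_0,e_1,\dots$ has at most $d$ terms.

Choose an integer $b\geq2$ with $2bc\geq\alpha+1$. The $d+1$ intervals $(Q^2,Q^{2b}]$, where $Q=R^{b^i}$ and $0\leq i\leq d$, are disjoint. Take $Q$ such that its interval contains no term of the sequence, and let $e'$ be the first term not exceeding $Q^2$. All earlier terms exceed $Q^{2b}$, whence $\md{e-e'}\leq dQ^{-2bc}$. Thus $C_*=b^d$ will do. \qed

\begin{lem}\label{shell}
Let $\Lambda>0$, $|v|\leq\Lambda$ and $Hu=Eu$. Put
\[
Z_E=\{k\in\Gamma:\ \big||k|^2-E\big|\leq2\Lambda\}.
\]
Then $Z_E$ lies on at most $4\Lambda/\mu+1$ spheres, and
\[
|u(k)|\leq\max_{k'\in Z_E}2^{-|k-k'|/\sigma}|u(k')|\qquad\forall k\in\Gamma.
\]
In particular, $\|u\|\lesssim\|u|_{Z_E}\|$.
\end{lem}

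\pf The first claim holds because $|k|^2\in\mu\Z$. For $k\notin Z_E$, the eigenvalue equation gives $|u(k)|\leq\frac12\max_{l\in S}|u(k-l)|$. Iterate this until $Z_E$ is reached. If that never happens, then $u(k)=0$. The last claim follows from Young's inequality. \qed

\subsection{Lattice points on spheres and small values of holomorphic functions}

\begin{lem}\label{annulus}
For a rational lattice $\Gamma'$ of rank at most $d$, there is an integer $C_1\geq1$ with the following property. Let $Z\subset\Gamma'$ lie on $M$ spheres, let $k_0\in\Gamma'$, and let $f:\N\to\N$ satisfy $f(L)\geq L$. Given an integer $L_0\geq2$, define $L_{i+1}=f(L_i^{C_1})$. Then, for one of the numbers $L=L_i^{C_1}$ with $0\leq i\leq M(d+1)$, no $k\in Z$ satisfies
\[
L<|k-k_0|\leq f(L).
\]
\end{lem}

\pf For each of the spheres, consider the affine span of those points of $Z$ on it that are within distance $L_i$ of $k_0$. Its dimension is nondecreasing in $i$ and lies between $-1$ and $d$. Hence there is an $i\leq M(d+1)$ for which none of the $M$ spans changes from $i$ to $i+1$.

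A point of $Z$ within distance $L_{i+1}$ of $k_0$ then lies on the circumsphere of a lattice simplex with vertices within distance $L_i$ of $k_0$. Here the circumsphere is taken in the affine span of the simplex. Nonzero Gram determinants of lattice vectors are bounded below. By Cramer's rule, the circumsphere is therefore within distance $L_i^{C_1}$ of $k_0$ for a suitable $C_1$. \qed

\begin{lem}\label{cartan}
Let $a,\delta>0$, let $R$ be large, and let $0<\gamma\leq R^{-\delta}$ and $0<\ell\leq R$. Let $F$ be holomorphic with $|F|\leq1$ on the disc $|s|\leq\ell$. Suppose that $|F(s_*)|\geq R^{-a}$ at some point with $|s_*|\leq\gamma\ell$. Then, for $\eta<R^{-2a}$, the set of real $s$ with $|s|\leq\gamma\ell$ and $|F(s)|\leq\eta$ has measure at most
\[
\frac{12a}{\delta}\,R\,(\eta R^{2a})^{\delta/(3a)}.
\]
\end{lem}

\pf Let $s_1,\dots,s_J$ be the zeros of $F$ in $|s|\leq\gamma^{1/2}\ell$. Divide $F$ by their Blaschke factors for the disc of radius $\ell$. The quotient $G$ satisfies $|F|\leq|G|\leq1$. At $s_*$, each factor has modulus at most $3\gamma^{1/2}\leq R^{-\delta/3}$, so that $J\leq3a/\delta$.

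The function $-\log|G|$ is nonnegative and harmonic on $|s|\leq\gamma^{1/2}\ell$. Harnack's inequality gives $|G|\geq R^{-2a}$ on $|s|\leq\gamma\ell$. On this disc, therefore,
\[
|F(s)|\geq R^{-2a}\prod_{j=1}^J\frac{|s-s_j|}{2\ell}.
\]
So $|F(s)|\leq\eta$ forces $s$ to be within $2R(\eta R^{2a})^{\delta/(3a)}$ of one of the $s_j$. \qed

\section{The local model at a flat}

In this section and the next, we fix a proper flat $W$, positive integers $\Lambda,N,\nu$ and a rational number $\delta>0$. We let $\rho$ and $\gamma$ be fixed rational powers of $R$ with
\begin{equation}\label{scales}
\rho\geq R^\delta,\qquad\rho^3\leq\gamma^{-1},\qquad\gamma^{-20}\leq R.
\end{equation}
We call these choices the {\it parameters}. There are countably many of them. Implied constants, and the meaning of ``$R$ large'', may depend on the parameters, but they are uniform in $|v|\leq\Lambda$.

\subsection{The gauge transformation}

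The formula for $H$ also defines an operator on $\ell^2(\Gamma^W\oplus\Gamma_W)$, which contains $\ell^2(\Gamma)$ as an invariant subspace. We work in this larger space.

\begin{defin}
\begin{rm}
A {\it centre} is a point $p\in\Gamma^W$ with $|p|\leq2R$ and $|p\cdot l|\geq\gamma^{-20}$ for all $l\in S\setminus W$. For such $l$ we put
\[
z_l=\frac1{2p\cdot l},\qquad\eps_l=v_lz_l=O(\gamma^{20}).
\]
\end{rm}
\end{defin}

Write $k=p+\xi$ and $\xi=m+q$, with $m\in\Gamma^W$ and $q\in\Gamma_W$. Then
\[
H-|p|^2=\Omega_p+K+\sum_{l\notin W}v_lT_l,\qquad\text{where}\quad\Omega_p=2p\cdot m,\quad K=|m|^2+H_W.
\]
Sums over $l\notin W$ always run over $S\setminus W$. The operator $K$ does not depend on $p$.

\begin{prop}\label{gauge}
The operator $Y=\sum_{l\notin W}\eps_lT_l$ is skew-adjoint, and on rapidly decreasing sequences
\[
e^Y(H-|p|^2)e^{-Y}=\Omega_p+K+\kappa_p+B_p.
\]
Here $\kappa_p$ is the scalar
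\begin{equation}\label{kappa}
\kappa_p=\sum_{l\notin W}v_lv_{-l}\,|l|^2z_l^2,
\end{equation}
and
\begin{equation}\label{B}
B_p=-\sum_{l\notin W}\eps_l\big((l\cdot\xi)T_l+T_l(l\cdot\xi)\big)+\sum_{\substack{l,l'\notin W\\ l+l'\neq0}}\eps_l\eps_{l'}(l\cdot l')T_{l+l'}.
\end{equation}
\end{prop}

\pf Skew-adjointness follows from $\eps_{-l}=-\bar\eps_l$. The shifts commute with each other, and $[\xi,T_l]=lT_l$. Hence $e^Y\xi e^{-Y}=\xi-\sum_{l\notin W}\eps_l\,l\,T_l$. Insert this into $2p\cdot\xi+|\xi|^2$. The linear term produces $-\sum_{l\notin W}v_lT_l$, which cancels that part of the potential. The quadratic term produces $\kappa_p+B_p$, where $\kappa_p$ collects the products with $l'=-l$. \qed

Each summand of (\ref{B}) has a {\it mode} $j$, namely $l$ or $l+l'$. It shifts $m$ by $(1-P_W)j$, and its commutator with $\Omega_p$ is $2p\cdot j$ times the summand.

\subsection{Blocks and their levels}

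Let $\Pi$ be the spectral projection of $H_W$ onto $(-\infty,\rho^2]$. Let $\mathsf P$ be the orthogonal projection onto
\[
\mathcal E=\ell^2\{m\in\Gamma^W:|m|\leq N\}\otimes\operatorname{Ran}\Pi.
\]
This space has dimension $O(\rho^d)$. On it, $\Omega_p+K$ is diagonal in the basis $\delta_m\otimes\psi$, where $\psi$ runs through a fixed orthonormal eigenbasis of $\operatorname{Ran}\Pi$. Since $|q|^2\leq H_W+\Lambda$, we have
\begin{equation}\label{norms}
\|\,|\xi|w\|\lesssim\rho\|w\|,\qquad\|Kw\|\lesssim\rho^2\|w\|\qquad\forall w\in\mathcal E.
\end{equation}
The {\it local model} at $p$ is the matrix
\[
L_p=\Omega_p+K+\mathsf PB_p\mathsf P\quad\text{on }\mathcal E.
\]
Until the end of section 3, all operators are compressed to $\mathcal E$ and we omit $\mathsf P$. This does not affect the commutation with $\Omega_p$.

\begin{defin}
\begin{rm}
Split the ordered eigenvalues of $\Omega_p+K$ on $\mathcal E$ into groups, cutting at every gap of length at least $2\gamma$. A {\it block} is a pair $(p,\Sigma)$, where $p$ is a centre and $\Sigma$ is such a group with at most $\nu$ elements. Its {\it interval} $I$ is the convex hull of $\Sigma$, enlarged by $\gamma$ on either side. Its {\it type} is the set of basis vectors $\delta_m\otimes\psi$ whose eigenvalues belong to $\Sigma$.
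\end{rm}
\end{defin}

There are $O(R^{2d})$ blocks. They depend only on the coefficients $v_l$ with $l\in W$.

We now vary one of the other coefficients. Given $h\in S\setminus W$, we replace $v_{\pm h}$ by $s\pm i\operatorname{Im}v_h$ in (\ref{kappa}) and (\ref{B}), where $s\in\C$. This defines $L_p(s)$ and
\begin{equation}\label{kappas}
\kappa_p(s)=\kappa_p(0)+2|h|^2z_h^2\,s^2.
\end{equation}
The given potential corresponds to $s=\operatorname{Re}v_h$.

\begin{lem}\label{analytic}
Let $(p,\Sigma)$ be a block. For $|s|\leq\gamma^2|p\cdot h|$, the matrix $L_p(s)$ has exactly $\#\Sigma$ eigenvalues $\lambda_i(s)$ inside the circle with diameter $I$. Their total Riesz projection is holomorphic in $s$.
\end{lem}

\pf The circle is at distance at least $\gamma$ from the spectrum of the Hermitian matrix $\Omega_p+K$. By (\ref{norms}) and (\ref{scales}), $\|B_p(s)\|\lesssim\rho\gamma^2=o(\gamma)$. \qed

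\begin{defin}
\begin{rm}
The numbers $\omega_i(s)=\lambda_i(s)+\kappa_p(s)$ are the {\it levels} of the block. For real $s$ they are real, and we number them increasingly. Their values at the given potential are denoted by $\omega_i$.
\end{rm}
\end{defin}

The next lemma shows that for real $s$, the motion of the levels is essentially that of the scalar $\kappa_p(s)$.

\begin{lem}\label{conj}
Let $\gamma^{-20}\leq t\leq|p\cdot h|$, and let $s$ be real with $|s|\leq\gamma^3|p\cdot h|$. Divide the summands of $B_p(s)$ into two Hermitian sums $B_1$ and $B_2$. Suppose that $B_1$ contains all summands whose coefficient involves only $\eps_{\pm h}$, and that $|p\cdot j|\geq t/2$ for every mode $j$ of $B_1$. Let $X$ be obtained from $B_1$ by dividing each summand of mode $j$ by $2p\cdot j$. Then $L_p(s)$ is unitarily equivalent to $\Omega_p+K+B_2+\Phi$, where
\begin{equation}\label{Phi}
\Phi=\int_0^1e^{\theta X}[X,K+B_2+\theta B_1]e^{-\theta X}\,d\theta,
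\end{equation}
and
\[
\|X\|\lesssim\rho/t,\qquad\|\Phi\|\lesssim\rho^3/t,\qquad\|B_2+\Phi\|\lesssim\gamma^{19}.
\]
In particular, $\lambda_i(s)$ is within $O(\gamma^{19})$ of the $i$-th element of $\Sigma$.
\end{lem}

\pf The matrix $X$ is skew-Hermitian and $[\Omega_p,X]=B_1$. Therefore
\[
e^X\Omega_pe^{-X}=\Omega_p-\int_0^1e^{\theta X}B_1e^{-\theta X}d\theta.
\]
Adding $e^X(K+B_1+B_2)e^{-X}$ and integrating by parts gives (\ref{Phi}).

Every summand of $B_2$ contains a factor $\eps_l$ with $l\neq\pm h$, so $\|B_2\|\lesssim\rho\gamma^{20}$. The remaining bounds follow from (\ref{norms}) and (\ref{scales}). For the last assertion, take $t=|p\cdot h|$ and let $B_1$ consist only of the summands it is required to contain. Their modes are $\pm h$ and $\pm2h$. \qed

\section{Separation of blocks}

\subsection{Separable pairs}

Quantities belonging to a second block $(p',\Sigma')$ are marked by a prime.

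\begin{defin}
\begin{rm}
Two blocks are {\it separable in the direction} $h\in S\setminus W$ if there is a real $s$ with $|s|\leq\gamma^3\min(|p\cdot h|,|p'\cdot h|)$ such that
\[
\md{\omega_i(s)-\omega'_{i'}(s)}>R^{-2}\qquad\forall i,i'.
\]
They are {\it separable} if this holds for some $h$.
\end{rm}
\end{defin}

Separability in the direction $h$ does not depend on $\operatorname{Re}v_h$.

\begin{lem}\label{far}
Let $R$ be large and $h\in S\setminus W$.
\begin{itemize}
\item[{\rm(i)}] Two blocks with $|p\cdot h|\geq2|p'\cdot h|$ are separable in the direction $h$.
\item[{\rm(ii)}] For every block and every $e\in\R$, there is an $s\in[0,\gamma^3|p\cdot h|]$ with $\md{\omega_i(s)-e}>R^{-2}$ for all $i$.
\end{itemize}
\end{lem}

\pf In case (i), let $0\leq s\leq\gamma^3|p'\cdot h|$. By (\ref{kappas}) and lemma \ref{conj}, there are constants $c_{ii'}$ with
\[
\omega_i(s)-\omega'_{i'}(s)=c_{ii'}+2|h|^2(z_h^2-z_h'^2)s^2+O(\gamma^{19}).
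\]
The middle term sweeps an interval of length $\asymp\gamma^6$. It thus takes a value at distance $\gtrsim\gamma^6$ from all the sets $-c_{ii'}+\mu\Z$, of which there are at most $\nu^2$. This proves (i), and (ii) is proved in the same way. \qed

Nearby centres need a finer argument, since the difference of their scalars can be much smaller than the error above. We show that for blocks of the same type, the errors almost cancel.

Let two blocks have the same type and distinct centres $p,p'$. Put $U=(p-p')^\perp$, a hyperplane containing $W$. Let $\delta_m\otimes\psi$ and $\delta_{m_0}\otimes\psi_0$ belong to the common type. In either block, their eigenvalues differ by less than $2\nu\gamma$. Hence $|2(p-p')\cdot(m-m_0)|<4\nu\gamma$. This number lies in $\mu\Z$, so it vanishes for large $R$. Consequently,
\begin{equation}\label{coset}
\text{the type is supported on }\{m\in m_0+U\},\qquad\Sigma'=\Sigma+2(p'-p)\cdot m_0.
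\end{equation}
Translations by $\mu\Z$ do not affect separability. When comparing such blocks, we therefore subtract $2(p'-p)\cdot m_0$ from $\Omega_{p'}$. Then $I'=I$, and $\Omega_{p'}=\Omega_p$ on $m_0+U$.

\begin{lem}\label{near}
Consider two blocks of the same type with distinct centres. Let $h$ realize the maximum
\[
\zeta=\max_{l\notin W}|z_l-z'_l|,
\]
and put $t=\min(|p\cdot h|,|p'\cdot h|)$. Suppose that $\frac12\leq z_h/z'_h\leq2$. Then, for large $R$ and $\frac12\gamma^3t\leq s\leq\gamma^3t$,
\begin{align}
|\kappa_p(s)-\kappa_{p'}(s)|&\asymp\gamma^6t\zeta\gtrsim\gamma^6/R,\label{signal}\\
|\lambda_i(s)-\lambda'_i(s)|&\lesssim\gamma^{17}t\zeta\qquad\forall i.\label{noise}
\end{align}
\end{lem}

\pf Since $S$ spans $\R^d$, we have $\zeta>0$ and $h\notin U$. For $l\in S\setminus U$, the number $(p-p')\cdot l$ is a nonzero multiple of $\mu$, so $|z_lz'_l|\lesssim\zeta$. It follows that
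\begin{equation}\label{sqrt}
|z_l|+|z'_l|\lesssim\zeta^{1/2}\quad\forall l\in S\setminus U,\qquad\text{and in particular}\quad t^{-1}\lesssim\zeta^{1/2}.
\end{equation}
Thus $t\zeta\gtrsim t^{-1}\gtrsim R^{-1}$. Moreover $|z_h^2-z_h'^2|\asymp\zeta/t$, while $\kappa_p(0)-\kappa_{p'}(0)=O(\zeta)=O(\gamma^{20}t\zeta)$. Now (\ref{signal}) follows from (\ref{kappas}).

To prove (\ref{noise}), apply lemma \ref{conj} to both blocks. We let $B_1$ consist of the summands involving only $\eps_{\pm h}$, together with the summands with coefficient
\[
\eps_{\pm h}\,\eps_l,\qquad\text{where }l\in U\text{ and }|p\cdot l|\leq t/2.
\]
As $p\cdot l=p'\cdot l$ on $U$, the division is the same for both blocks. Each mode $j$ of $B_1$ satisfies
\[
|p\cdot j|,\ |p'\cdot j|\geq\frac t2,\qquad\Big|\frac1{p\cdot j}-\frac1{p'\cdot j}\Big|\lesssim\frac{|(p-p')\cdot h|}{t^2}\lesssim\zeta.
\]
Furthermore, $|\eps_{\pm h}-\eps'_{\pm h}|\lesssim t\zeta$, and $|\eps_l-\eps'_l|\lesssim\zeta$ for $l\neq\pm h$. In $B_2$, a factor $\eps_{\pm h}$ is always accompanied by a factor $O(\gamma^{20})$. Hence
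\[
\|B_1-B'_1\|\lesssim\rho t\zeta,\qquad\|B_2-B'_2\|\lesssim\rho\zeta+\gamma^{20}t\zeta,\qquad\|X-X'\|\lesssim\rho\zeta.
\]
Formula (\ref{Phi}) now gives $\|\Phi-\Phi'\|\lesssim\rho^3\zeta$. Since $t\geq\gamma^{-20}$, we obtain
\begin{equation}\label{lip}
\|(B_2+\Phi)-(B'_2+\Phi')\|\lesssim\gamma^{19}t\zeta.
\end{equation}

It remains to account for the difference between $\Omega_p$ and $\Omega_{p'}$. Decompose $\mathcal E$ according to whether or not $m\in m_0+U$, and write
\[
\Omega_p+K+B_2+\Phi=\begin{pmatrix}\mathsf A&\mathsf G\\ \mathsf G^*&\mathsf D\end{pmatrix}.
\]
A summand of $B_2$ contributes to $\mathsf G$ only if its mode is not in $U$. It then contains a factor $\eps_l$, $l\neq\pm h$, with $l\notin U$ or $|p\cdot l|>t/2$. In both cases this factor is $O(\zeta^{1/2})$ by (\ref{sqrt}). Together with $\|\Phi\|\lesssim\rho^3/t$, this shows that $\|\mathsf G\|\lesssim\gamma^{-1}\zeta^{1/2}$.

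By (\ref{coset}) and lemma \ref{conj}, the spectrum of $\mathsf D$ is at distance at least $\gamma/2$ from $I$. The matrix $\mathsf A$ has $\#\Sigma$ eigenvalues in $I$, and none within $\gamma/2$ of the endpoints. For $\lambda\in I$, the number of eigenvalues of the full matrix below $\lambda$ is the sum of the negative indices of
\[
\mathsf D-\lambda\qquad\text{and}\qquad\mathsf A-\lambda-\mathsf G(\mathsf D-\lambda)^{-1}\mathsf G^*.
\]
The first index is constant on $I$. So $\lambda_i(s)$ differs from the $i$-th eigenvalue of $\mathsf A$ in $I$ by at most
\[
2\|\mathsf G\|^2/\gamma\lesssim\gamma^{-3}\zeta\leq\gamma^{17}t\zeta.
\]
The same holds for the second block. Finally, $\Omega_p=\Omega_{p'}$ on $m_0+U$, so (\ref{lip}) bounds $\|\mathsf A-\mathsf A'\|$. This proves (\ref{noise}). \qed

The lemma compares levels with equal indices. Coincidences between different indices can be ruled out once sufficiently many blocks are present.

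\begin{prop}\label{ramsey}
There is a number $J=J(\nu,S)$ such that, for large $R$, any $J$ distinct blocks of the same type include a separable pair.
\end{prop}

\pf Distinct blocks of the same type have distinct centres. Suppose that no pair is separable. Colour each pair by a vector $h$ realizing its $\zeta$. By Ramsey's theorem, we may pass to a large subfamily in which $h$ is the same for all pairs and $p\cdot h$ has constant sign. By lemma \ref{far}(i), the numbers $|p\cdot h|$ are within a factor two of each other. Put $s=\gamma^3\min|p\cdot h|$, the minimum being taken over the subfamily. Translate the blocks so that their intervals agree. Lemma \ref{near} then applies to every pair at this common value of $s$, which we drop from the notation.

Order the blocks by increasing $\kappa$. All differences of levels are smaller than $\mu/2$. Hence, for each pair of blocks, there are indices $(i,i')$ such that the $i$-th level of the earlier block is within $R^{-2}$ of the $i'$-th level of the later one. A second application of Ramsey's theorem gives three blocks, with $\kappa^1<\kappa^2<\kappa^3$, for which $(i,i')$ is the same for all three pairs.

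Let $\Delta=\kappa^3-\kappa^1$. By (\ref{signal}) and (\ref{scales}), $R^{-2}=o(\Delta)$. By (\ref{signal}) and (\ref{noise}), eigenvalues $\lambda$ with equal indices in the three blocks differ by $o(\Delta)$. The three coincidences therefore say that each of
\[
\kappa^2-\kappa^1,\qquad\kappa^3-\kappa^2,\qquad\kappa^3-\kappa^1
\]
equals $\lambda^1_i-\lambda^1_{i'}+o(\Delta)$. The first two add up to the third, so $\Delta=o(\Delta)$, which is impossible. \qed

\subsection{Generic coefficients}

\begin{prop}\label{generic}
There is an integer $\alpha=\alpha(\nu,\delta,d)\geq1$, independent of $N$, with the following property. For almost every $v$ with $|v|\leq\Lambda$, and for all powers of two $R$ beyond a threshold depending on $v$ and the parameters,
\begin{itemize}
\item[{\rm(i)}] the levels of any two separable blocks satisfy $\md{\omega_i-\omega'_{i'}}>R^{-\alpha}$;
\item[{\rm(ii)}] the levels of any block satisfy $\md{\omega_i-e}>Q^{-\alpha}$ whenever $Q\geq R$ is a power of two, $W'\subset W$ is a flat, and $e\leq Q^2$ is an eigenvalue of $H_{W'}$.
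\end{itemize}
\end{prop}

\pf Fix $h\in S\setminus W$, and fix all real coordinates of $v$ other than $\operatorname{Re}v_h$. This determines the blocks, the pairs separable in the direction $h$, and the eigenvalues $e$ occurring in (ii). For a pair separable in this direction, put $t=\min(|p\cdot h|,|p'\cdot h|)$ and
\[
F(s)=\prod_{i,i'}\frac12\sin\frac{\pi(\omega_i(s)-\omega'_{i'}(s))}{\mu}.
\]
The product is symmetric in each group of levels, so by lemma \ref{analytic} it is holomorphic for $|s|\leq\ell:=\gamma^2t$. On this disc the levels have imaginary parts $O(\gamma)$, and hence $|F|\leq1$. Separability gives a point $|s_*|\leq\gamma\ell$ with $|F(s_*)|\geq R^{-3\nu^2}$. Note also that $\gamma\ell\geq\Lambda$.

If (i) fails for this pair at $\operatorname{Re}v_h=s$, then $|F(s)|\lesssim R^{-\alpha}$. By lemma \ref{cartan} with $a=3\nu^2$, the set of such $s$ has measure $O(R^{-4d-2})$, provided that
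\[
1+\frac{\delta(6\nu^2-\alpha)}{9\nu^2}\leq-4d-2.
\]
We choose $\alpha$ accordingly. There are $O(R^{4d})$ pairs. The exceptional sets are Borel, because eigenvalues and spectral projections are Borel functions of $v$, and the point $s$ in the definition of separability can be taken rational. By Fubini's theorem, (i) fails at a given $R$ on a set of measure $O(R^{-2})$.

For (ii), use $F(s)=\prod_i\frac12\sin(\pi(\omega_i(s)-e)/\mu)$ and lemma \ref{far}(ii). The same computation gives measure $O(Q^{-4d-2})$ for each block and each $e$. For a given $Q$, there are $O(Q^{3d}\log Q)$ choices of $R\leq Q$, of a block and of $e$. So (ii) fails at a given $Q$ on a set of measure $O(Q^{-2})$.

Both bounds are summable, and the Borel--Cantelli lemma completes the proof. \qed

\section{Localization of eigenfunctions}

\subsection{The block attached to a Fourier coefficient}\label{setup}

Let $d\geq1$. We consider a potential $v$ with the following property:
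\begin{equation}\label{hyp}
\parbox{0.82\textwidth}{\it $H_W$ is regular for every proper flat $W$, and the conclusion of proposition \ref{generic} holds for every choice of the parameters with $\Lambda\geq|v|$.}
\end{equation}
Fix an integer $n>d$. From now on, constants may depend on $v$ and $n$. The parameters are chosen in the following order.

\begin{enumerate}
\item Take a positive integer $\Lambda\geq|v|$. Take integers $M_0$ and $\tau_0\geq n$, and a number $c>0$, for which (R2) and (R3) hold for all proper flats.

\item Apply lemma \ref{annulus} to $Z_E$, with $L_0=\lceil r^2\rceil$ and $f(L)=4L$. We obtain an integer $C_0$ such that, for large $r$ and any $E$ and $k_0\in\Gamma$, there is an $L$ with
\begin{equation}\label{lump}
r^2\leq L\leq\tfrac13r^{C_0/2},\qquad Z_E\cap\{L<|k-k_0|\leq4L\}=\emptyset.
\end{equation}

\item Put $A=20C_0(\tau_0+1)+1$ and $\delta=\frac13A^{-\#S-1}$. For $0\leq j\leq\#S$, define
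\[
r=r_j=R^{\delta A^j},\qquad\rho=r^{C_0},\qquad g=\tfrac12\rho^{-\tau_0},\qquad\gamma=\rho^{-\tau_0-1}.
\]
Then (\ref{scales}) holds, $\gamma^{-20}=r^{A-1}$, and $r^A\leq R^{1/3}$.

\item For a proper flat $W$ and an integer $D\geq2$, put
\begin{gather*}
\nu=M_0\,\#\{m\in\Gamma^W:|m|\leq D\},\qquad\alpha=\alpha(\nu,\delta,d),\\
\beta=\alpha\,C_*(\alpha,c,d)+1,\qquad i_0=\lceil(n+\beta+1)/\delta\rceil,\\
N=N(D)=D+2\sigma(i_0+1).
\end{gather*}
This is not circular, because $\alpha$ does not depend on $N$. We only use the finitely many values of $D$ which lemma \ref{annulus} produces for $M_0$ spheres in $\Gamma^W$, with $L_0=2$ and $f(D)=2N(D)$. Let $\beta^*$ be the largest value of $\beta$ that occurs.
\end{enumerate}

Thus the parameters of section 2 are determined by a triple $(j,W,D)$ ranging over a finite set.

\begin{lem}\label{attach}
Let $R$ be large, and let $u$ be a normalized eigenvector of $H$ with eigenvalue $E\in(R,R^2]$. Let $k_0\in Z_E$ satisfy $|u(k_0)|\geq R^{-n}$. Then there are a triple $(j,W,D)$ and a block $(p,\Sigma)$ for this triple with the following properties.
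\begin{itemize}
\item[{\rm(i)}] We have $k_0=p+q_0$ with $q_0\in\Gamma_W$ and $|q_0|\lesssim r$. Moreover,
\[
|u(k_0)|\leq\sum_\psi|\psi(q_0)|+O(r^{-n}),
\]
where $\psi$ runs over the basis vectors of $\operatorname{Ran}\Pi$ whose eigenvalue $e$ satisfies $\md{e-E}\leq g$.
\item[{\rm(ii)}] Only such vectors $\psi$ occur in the type of the block.
\item[{\rm(iii)}] One of the levels of the block satisfies $\md{\omega_i-E}\leq R^{-\beta}$.
\end{itemize}
\end{lem}

\pf {\it Choice of the flat.} One of the $\#S+1$ disjoint intervals $(r_j,r_j^A)$ contains none of the numbers $|k_0\cdot l|$, $l\in S$. Fix such a $j$, and let $W$ be spanned by the $l\in S$ with $|k_0\cdot l|\leq r$. Then $q_0=P_Wk_0$ has length $O(r)$. Since $|k_0|\gtrsim R^{1/2}$, the flat is proper. For $p=k_0-q_0$ and $l\in S\setminus W$ we have $|p\cdot l|\geq r^A-O(r)\geq\gamma^{-20}$. So $p$ is a centre. Put $y=E-|p|^2=O(r^2)$.

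{\it Cutting off.} Let $L$ be as in (\ref{lump}), and let $\chi$ be the indicator function of $\{|k-k_0|\leq2L\}$. Lemma \ref{shell} gives $\|(H-E)\chi u\|=O(R^{-\infty})$. By proposition \ref{gauge}, the vector $w=e^Y\chi u$ satisfies
\begin{equation}\label{quasi}
\|(\Omega_p+K+\kappa_p+B_p-y)w\|=O(R^{-\infty}),
\end{equation}
where the operators are not compressed.

The vector $\chi u$ is supported in $|\xi|\leq\rho^{1/2}$. In the exponential series, each factor $Y$ has norm $O(\gamma^{20})$ and enlarges the support by at most $\sigma$. Therefore
\begin{equation}\label{moments}
\|w-\chi u\|\lesssim\gamma^{20},\qquad\|\,|\xi|^bw\|\lesssim\rho^{b/2}\quad\text{for each fixed }b.
\end{equation}
It follows that $\|(1+|m|)H_W^bw\|\lesssim\rho^{b+1}$ for each $b$. As $H_W>\rho^2$ on the range of $1-\Pi$, we conclude that
\begin{equation}\label{tail}
\|(1+|\xi|)(1-\Pi)w\|=O(R^{-\infty}).
\end{equation}

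{\it Proof of} (i). By (\ref{moments}), $\|(\kappa_p+B_p)w\|\lesssim\gamma^{19}$. The component $m=0$ of (\ref{quasi}) thus reads $\|(H_W-y)w(0,\cdot)\|\lesssim\gamma^{19}$. Since $g\geq\gamma$, the vector $w(0,\cdot)$ is within $O(\gamma^{18})$ of its spectral projection onto $[y-g,y+g]$. The eigenvalues $e$ in this interval satisfy $e\leq\rho^2$ and $\md{e-E}\leq g$. Evaluating at $q_0$, and using (\ref{moments}) and $\gamma\leq r^{-n}$, we obtain (i).

{\it Choice of $D$.} Call $m\in\Gamma^W$ {\it resonant} if
\[
\big||p+m|^2+e-E\big|\leq g\qquad\text{for some eigenvalue $e\leq\rho^2$ of $H_W$.}
\]
By (R2) for $H_W$, at most $M_0$ eigenvalues $e$ occur here. Each of them determines $|p+m|^2\in\mu\Z$. So the resonant points lie on $M_0$ spheres. Lemma \ref{annulus} provides a $D$ such that none of them satisfies $D<|m|\leq2N$.

Let $w_m=\Pi w(m,\cdot)$. For nonresonant $m$, the restriction of $\Omega_p+K-y$ to $\delta_m\otimes\operatorname{Ran}\Pi$ has an inverse of norm at most $1/g$. From (\ref{quasi}) and (\ref{tail}) we get
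\[
\|w_m\|\leq\rho^{-1}\max_{|m'-m|\leq2\sigma}\|w_{m'}\|+O(R^{-\infty})\qquad\text{for }D<|m|\leq2N.
\]
If $\big||m|-N\big|\leq2\sigma$, this can be iterated $i_0$ times, and gives $\|w_m\|\lesssim\rho^{-i_0}$. Only these components are affected when the equation is truncated at $|m|=N$. Hence
\begin{equation}\label{model}
\|(L_p+\kappa_p-y)\mathsf Pw\|\lesssim\rho^{-i_0}\leq R^{-n-\beta-1}.
\end{equation}

{\it Proof of} (ii) {\it and} (iii). The number $u(k_0)$ is the value of $e^{-Y}w$ at $m=0$, $q=q_0$. The part of $w$ with $|m|>N$ contributes $O(\gamma^{20N/\sigma})=O(\rho^{-i_0})$ to this value. With (\ref{tail}), this gives $\|\mathsf Pw\|\geq\frac12R^{-n}$. By (\ref{model}), the Hermitian matrix $L_p$ has an eigenvalue $\lambda$ with
\[
|\lambda+\kappa_p-y|\leq R^{-\beta}.
\]
Both $\lambda$ and $y$ are then within $O(\gamma^{19})$ of an eigenvalue of $\Omega_p+K$ on $\mathcal E$. Let $\Sigma$ be the group containing that eigenvalue.

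The eigenvalues of $\Omega_p+K$ on $\mathcal E$ that lie in $[y-g,y+g]$ come from resonant points, which satisfy $|m|\leq D$. There are therefore at most $\nu$ of them. Since the gaps within $\Sigma$ are smaller than $2\gamma$ and $\nu\gamma=o(g)$, the group $\Sigma$ cannot leave this interval. So $(p,\Sigma)$ is a block and satisfies (ii). Its level $\lambda+\kappa_p$ satisfies (iii), because $y-E\in\mu\Z$. \qed

We say that this block is {\it attached} to $u$ and $k_0$. At least one point $k_0$ as in the lemma always exists, because $\|u|_{Z_E}\|\gtrsim1$, $\#Z_E\lesssim R^d$ and $n>d$.

\subsection{Generic regularity}

\begin{prop}\label{common}
Assume {\rm(\ref{hyp})}. There is a constant $C$ such that, for every large power of two $R$ and every $x\in\R$, there is a set $\mathcal C$ of at most $C$ points with the following property. The estimate {\rm(\ref{loc})} holds for all normalized eigenvectors whose eigenvalue satisfies
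\begin{equation}\label{window}
R<E\leq R^2,\qquad\md{E-x}\leq R^{-\beta^*}.
\end{equation}
In addition, the number of eigenvalues satisfying {\rm(\ref{window})} is bounded independently of $R$ and $x$.
\end{prop}

\pf Consider all blocks attached to such eigenvectors, and fix one of the finitely many triples $(j,W,D)$. Since $R^{-\beta^*}\leq g$, the eigenvalues $e$ in lemma \ref{attach} satisfy $\md{e-x}\leq2g=\rho^{-\tau_0}$. By (R2) for $H_W$, the vectors $\psi$ in that lemma belong to a single list of at most $M_0$ vectors. Hence only boundedly many types occur.

By lemma \ref{attach}(iii), any two of our blocks have levels with
\[
\md{\omega_i-\omega'_{i'}}\leq4R^{-\beta}\leq R^{-\alpha}.
\]
By proposition \ref{generic}(i), they are not separable. Proposition \ref{ramsey} now bounds the number of blocks of each type. The total number of attached blocks is therefore bounded.

For each listed vector $\psi$, let $\mathcal C_\psi$ be the set given by (R1) for $H_W$. Let $\mathcal C$ consist of $0$, the centres $p$ of the attached blocks, and the corresponding sets $p+\mathcal C_\psi$. We first verify (\ref{loc}) for $k\in Z_E$. If $|u(k)|<R^{-n}$, it holds because $|k|\leq2R$ and $0\in\mathcal C$. Otherwise it follows from lemma \ref{attach}(i), the error term being covered by $|k-p|\lesssim r$. Lemma \ref{shell} extends (\ref{loc}) from $Z_E$ to $\Gamma$, with a larger constant.

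As $n>d$, each of these eigenvectors has half of its squared norm on the lattice points within a bounded distance of $\mathcal C$. This is one and the same set, of bounded cardinality. Bessel's inequality bounds the size of an orthonormal family with this property. \qed

\begin{theo}\label{reg}
If $S$ spans $\R^d$, then $H$ is regular for almost every $v$.
\end{theo}

\pf We use induction on $d$, the case $d=0$ being trivial. By the induction hypothesis and proposition \ref{generic}, almost every $v$ satisfies (\ref{hyp}). Fix such a $v$.

Let $R$ run through the numbers $2^{2^i}$. The intervals $(R,R^2]$ partition $(2,\infty)$, and we call $R$ the {\it scale} of the eigenvalues in $(R,R^2]$. The finitely many eigenvalues whose scale is not large can be disregarded. They only change the constants in (R1) and (R2), by lemma \ref{shell}.

Property (R1) follows from proposition \ref{common} with $x=E$, since $n>d$ was arbitrary. For the other two properties, fix $n=d+1$. For each large eigenvalue $E$, choose an attached block, and denote its flat by $W(E)$. By lemma \ref{attach}(ii), there is an eigenvalue $e$ of $H_{W(E)}$ with
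\begin{equation}\label{down}
\md{E-e}\leq g\leq R^{-\delta}\leq E^{-\delta/2}.
\end{equation}
This proves (R3).

For (R2), put $\tau=2\beta^*$, and consider the eigenvalues $E\leq Q_0^2$ with $\md{E-x}\leq Q_0^{-\tau}$. Their scales satisfy $R<Q_0^2$, so they satisfy (\ref{window}). By proposition \ref{common}, each scale contributes boundedly many of them. It remains to bound the number of scales.

Suppose that two such eigenvalues $E$ and $\tilde E$ have the same flat $W=W(E)=W(\tilde E)$, and that their scales satisfy $\tilde R\geq R^{\beta^*/\delta}$. Let $\alpha$, $\beta$ and the level $\omega_i$ of lemma \ref{attach}(iii) belong to the block chosen for $E$. Applying (\ref{down}) to $\tilde E$, we find an eigenvalue $e$ of $H_W$ with
\[
\md{\omega_i-e}\leq R^{-\beta}+2R^{-\beta^*}+\tilde R^{-\delta}\leq4R^{-\beta}.
\]
Let $Q$, $W'\subset W$ and $e'\leq Q^2$ be given by lemma \ref{descent}. Since $Q\leq R^{C_*}$ and $\beta=\alpha C_*+1$, we obtain
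\[
\md{\omega_i-e'}\leq4R^{-\beta}+\tfrac12Q^{-\alpha}\leq Q^{-\alpha}.
\]
This contradicts proposition \ref{generic}(ii).

Hence each flat accounts for at most $1+\log_2(\beta^*/\delta)$ scales. There are finitely many flats, and (R2) follows. \qed

\subsection{Uniform bounds on the torus}\label{last}

We now drop the assumption that $S$ spans $\R^d$.

\begin{theo}\label{main}
Consider a rational flat torus of dimension $d$, a finite symmetric set $S$ of nonzero frequencies, and the real potentials $V=\sum_{l\in S}v_le^{il\cdot x}$.
\begin{itemize}
\item[{\rm(a)}] Suppose that $\dim\operatorname{span}S\geq d-1$. Then, for almost every $v$, the eigenvalues of $-\Delta+V$ have bounded multiplicities, the Fourier coefficients of the eigenfunctions have the localization property {\rm(R1)}, and there is a constant $C$ such that every eigenfunction $\varphi$ satisfies
\[
\|\varphi\|_{L^\infty}\leq\sum_{k\in\Gamma}|\hat\varphi(k)|\leq C\|\varphi\|_{L^2}.
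\]
\item[{\rm(b)}] Suppose that $\dim\operatorname{span}S\leq d-2$. Then, for every $v$, the multiplicities and the ratios $\|\varphi\|_{L^\infty}/\|\varphi\|_{L^2}$ are unbounded.
\end{itemize}
\end{theo}

\pf The inequality in (a) follows by summing (\ref{loc}) with $n=d+1$. If $S$ spans $\R^d$, the other assertions of (a) are contained in theorem \ref{reg}.

Suppose that $W=\operatorname{span}S$ is a hyperplane. Then $H$ is a restriction of $|p|^2+H_W$ on $\ell^2(\Gamma^W)\otimes\ell^2(\Gamma_W)$, where $\Gamma^W$ has rank one. Apply theorem \ref{reg} to $H_W$, choosing $\mu$ so that also $|p|^2\in\mu\Z$ on $\Gamma^W$. An eigenspace is spanned by the vectors $\delta_p\otimes\psi$ with $H_W\psi=e\psi$ and $|p|^2+e=E$. By (R2), at most $M$ vectors $\psi$ occur, and each occurs with at most two values of $p$. So the multiplicities are at most $2M$, and (R1) passes from $H_W$ to $H$.

In case (b), let again $W=\operatorname{span}S$. The lattice $\Gamma\cap W^\perp$ has rank at least two. It has arbitrarily many vectors of equal length, since the representation numbers of a positive definite integral binary form are unbounded. Translating one eigenvector supported in $\Gamma\cap W$ by these vectors gives eigenspaces of arbitrarily large dimension $m$. If $\varphi_1,\dots,\varphi_m$ is an orthonormal basis of such a space, then $\sum|\varphi_i(x_0)|^2\geq m$ at some point $x_0$. The eigenfunction $\sum\overline{\varphi_i(x_0)}\varphi_i$ therefore has ratio at least $\sqrt m$. \qed

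\begin{cor}
On every rational flat torus, the potentials for which $-\Delta+V$ has bounded multiplicities and uniformly bounded normalized eigenfunctions are dense among real potentials in the $C^\infty$ topology.
\end{cor}

\pf Trigonometric polynomials are dense, and the frequency set of any of them can be enlarged to a spanning set. The constant term does not affect the eigenfunctions. Now apply theorem \ref{main}(a). \qed

\begin{remark}
\begin{rm}
When $S$ spans $\R^d$, theorem \ref{reg} also gives a quantitative form of bounded multiplicity. If $E_1\leq E_2\leq\dots$ are the eigenvalues, then (R2) implies that
\[
E_{i+M}-E_i\geq E_{i+M}^{-\tau/2}
\]
for all large $i$. The stronger formulation modulo $\mu$ is what the induction needs, because the directions orthogonal to a flat shift the spectrum of its averaged operator by elements of $\mu\Z$. \bems
\end{rm}
\end{remark}

\end{document}
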